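# Beyond the Square-Root Barrier: Efficiently Computable Bounds on Multilinear and Robust Matrix Norms over Ellitopes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Semidefinite relaxation bounds a bilinear form on a product of two ellitopes within a logarithmic factor. For forms with $d\ge3$ arguments, the known polynomial time methods lose essentially $\sqrt n$ for every additional $n$-dimensional argument. We show that a moment relaxation of fixed level loses only $(nK)^{1/4}$ per additional ellitope of size $K$, and $n^{1/2-1/(2p)}$ per additional $\|\cdot\|_p$-ball, up to an arbitrarily small power of the problem size. Two of the arguments may range over any semidefinite representable ellitopes. For bounded $K$, the exponent $1/4$ is the best possible for these relaxations. As applications, we obtain fourth-root tightness factors for robust operator norms of uncertain matrices, and an $m^{1/5+\epsilon}$-approximation of the maximum of a cubic form with $m$ monomials over the Boolean cube. The main tool is a de Finetti type theorem for pseudo-expectations.

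## 1. Introduction

This paper deals with the following problem.

**M.** [approximating multilinear norms] *Given ellitopes $\mathcal X_j\subset\mathbf R^{n_j}$ of ellitopic sizes $K_j$, $j\le d$, and a $d$-linear form $A$, build an efficiently computable and provably tight upper bound on*
$$\|A\|=\max\{A(x_1,\dots,x_d):\ x_j\in\mathcal X_j,\ j\le d\}.$$

A typical ellitope of size $K$ is a bounded intersection of $K$ ellipsoids or elliptic cylinders centered at the origin. Throughout, $d$ is fixed and $N=\sum_j(n_j+K_j)$.

Juditsky, Kotsalis and Nemirovski [1] study two cases of **M**. For $d=2$, which is the case of operator norms, their bound is tight within $O(1)\sqrt{\ln(2K_1)\ln(2K_2)}$. For $d=3$ with $\mathcal X_1$ a box, which is the case of robust norms of uncertain matrices, an extra factor of order $\sqrt\kappa$ appears, as in the Matrix Cube Theorem [2]. Here $\kappa$ is the largest rank of a perturbation, and it can be as large as the dimension.

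We prove that for all $d\geq3$ and $\epsilon>0$ there is a semidefinite program of polynomial size whose optimal value $\mathrm{Opt}(A)$ is convex in $A$ and satisfies
$$\|A\|\le \mathrm{Opt}(A)\le C(d,\epsilon)\,N^\epsilon\prod_{j\le d-2}\big(n_j\min[n_j,K_j]\big)^{1/4}\,\|A\|.\tag{1}$$
The last two ellitopes affect (1) only through $N^\epsilon$. We assume them to be semidefinite representable. When $\mathcal X_j$ is a $\|\cdot\|_p$-ball with $2\le p<\infty$, its factor in (1) can be replaced with $n_j^{1/2-1/(2p)}$.

• *Relation to existing literature.* To our knowledge, all earlier worst-case guarantees for **M** with $n_j=n$ have the exponent $(d-2)/2$. They are due to He, Li and Zhang [3] for intersections of ellipsoids, to Khot and Naor [4] for cubic forms on the cube, and to Hou and So [5] for $\|\cdot\|_p$-balls. The known analyses of fixed-level moment relaxations [6, 7, 8] give the same exponent. Polynomially better guarantees are known for random forms [9] and for $2\to q$ norms [10]. The table compares the tightness factors, with logarithms and $N^\epsilon$ omitted.

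| Setting | Earlier | This paper |
|---|---|---|
| $d-2$ ellipsoids and two arbitrary ellitopes | $n^{(d-2)/2}$ | $n^{(d-2)/4}$ |
| intersections of $K\le n$ ellipsoids | $n^{(d-2)/2}$ | $(nK)^{(d-2)/4}$ |
| $\ell_p$-balls, $2\le p<\infty$ | $n^{(d-2)/2}$ | $n^{(d-2)(1-1/p)/2}$ |
| cubic form with $m$ monomials on the cube | $m^{1/4}$ | $m^{1/5}$ |

• *Sources of the technique.* We use one recent result in an essential way: the weak multiplicativity of injective norms, proved by Guo, Yao and Zhou [11] and, as reported there, independently by Nilsson. Reweighting of pseudo-expectations comes from Barak, Kothari and Steurer [12]. Drawing $d-2$ arguments at random goes back to [4]. The row and column estimates in Section A.4 are modeled on the noncommutative Khintchine inequality [13] and on Pisier's operator Hilbert space [14]. Doubling a tensor by the Cauchy–Schwarz inequality is familiar from reflection positivity and Gowers norms. The main new ingredient is Theorem A.1.

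• *What is not proved.* When all the $\mathcal X_j$ are boxes, (1) does not improve the exponent of the dimension. Our gains in that case, given in Section 4, are in terms of other parameters. As in [1], we bound the optimal value and do not construct a near-optimal point. The required level of the relaxation is obtained by compactness, and we do not estimate it.

*Structure of the paper.* Section 2 collects background. Section 3 defines the bound and states the main theorem, and Section 4 applies it. Technical proofs are in the appendix.

## 2. Preliminaries: ellitopes and tensor powers

Below, $|\cdot|$ is the Euclidean norm, $\|\cdot\|_F$ is the Frobenius norm of a matrix or tensor, and $\|\cdot\|_{\mathcal X}$ is the norm with unit ball $\mathcal X$.

### 2.1. Ellitopes and their normalization

A *basic ellitope of size $K$* [1] is a set
$$\mathcal X=\{x\in\mathbf R^n:\ \exists t\in\mathcal T:\ x^TT_ix\le t_i,\ i\le K\}.$$
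Here $T_i\succeq0$ and $\sum_iT_i\succ0$. The set $\mathcal T\subset\mathbf R^K_+$ is convex and compact, has nonempty interior, and contains $t'$ whenever $0\le t'\le t\in\mathcal T$. General ellitopes are linear images of basic ones. The linear map can be absorbed into $A$, so we consider basic ellitopes only.

The *covariance set* of $\mathcal X$ is
$$\mathcal S=\{X\succeq0:\ \exists t\in\mathcal T:\ \mathrm{Tr}(T_iX)\le t_i,\ i\le K\}.$$
It is convex and compact, and it contains $X'$ whenever $0\preceq X'\preceq X\in\mathcal S$. Moreover, $x\in\mathcal X$ if and only if $xx^T\in\mathcal S$.

We call $\mathcal X$ *semidefinite representable* if $\mathcal T$ is given as a projection of the solution set of a linear matrix inequality. This covers intersections of ellipsoids and $\|\cdot\|_p$-balls with $p\ge2$ rational or infinite. In this case
$$\mathcal S=\{X:\ \exists u:\ \mathcal L(1,X,u)\succeq0\}\tag{2}$$
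for an explicit linear map $\mathcal L$ into symmetric matrices.

**Lemma 2.1.** *Let the entries of a random vector $\zeta$ be polynomials of degree at most $d$ in independent standard Gaussian variables, and let $\mathbf E\,\zeta\zeta^T\in\mathcal S$. Then $(\mathbf E\|\zeta\|_{\mathcal X}^4)^{1/4}\le C_d\ln^{d/2}(2K)$.*

We call $\mathcal X$ *normalized* if $\mathrm{Tr}\,X\le1$ for all $X\in\mathcal S$ and $I/(2n)\in\mathcal S$. A normalized ellitope lies in the unit Euclidean ball and contains the ball of radius $(2n)^{-1/2}$.

**Lemma 2.2.** *A linear change of variables, found by convex optimization, makes $\mathcal X$ normalized and ensures $\|x\|_{\mathcal X}\le\sqrt{2\min[n,K]}\,|x|$ for all $x$.*

### 2.2. Tensor powers

Let $\Theta$ be a $q$-linear form on Euclidean spaces $H_1,\dots,H_q$. Denote by $\|\Theta\|_{\rm inj}$ the maximum of $|\Theta(u_1,\dots,u_q)|$ over *complex* unit vectors. We regard $\Theta^{\otimes m}$ as a $q$-linear form on $H_1^{\otimes m},\dots,H_q^{\otimes m}$.

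**Theorem 2.3** [11, Theorem 1 and Lemma 3.2]. *For all $\Theta$ and $m\geq1$,*
$$\|\Theta^{\otimes m}\|_{\rm inj}\le\big(\|\Theta\|_{\rm inj}\|\Theta\|_F\big)^{m/2}.$$

## 3. Bounding multilinear norms

### 3.1. Problem setting and main result

Put $k=d-2$, and write $y=x_{d-1}$ and $z=x_d$. Assume that

- $\mathcal X_1,\dots,\mathcal X_k$ lie in the unit Euclidean balls;
- $\mathcal X_{d-1}$ and $\mathcal X_d$ are normalized, and their covariance sets $\mathcal S_j$ are given by (2) with maps $\mathcal L_j$.

We use a standard moment relaxation [15, 16]. A *pseudo-expectation of level $\ell\ge d$* is a linear functional $\mathsf E$ on polynomials in $x=(x_1,\dots,x_d)$ of degree at most $2\ell+2$ with the following properties.

1. $\mathsf E1=1$, and $\mathsf Ep^2\ge0$ whenever $\deg p\le\ell+1$.
2. $\mathsf E[p^2(1-|x_j|^2)]\ge0$ whenever $\deg p\le\ell$ and $j\le d$.
3. For $j=d-1,d$ there is a linear map $\mathsf U_j$ such that the block matrix
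$$\Big[\mathcal L_j\big(\mathsf E[pp'],\ \mathsf E[pp'x_jx_j^T],\ \mathsf U_j[pp']\big)\Big]_{p,p'},$$
indexed by the monomials of degree at most $\ell$, is positive semidefinite.

Our bound is
$$\mathrm{Opt}_\ell(A)=\sup\{\mathsf E\,A(x_1,\dots,x_d):\ \mathsf E\text{ is a pseudo-expectation of level }\ell\}.$$
For fixed $\ell$ this is a semidefinite program of polynomial size, and its value is convex in $A$. Evaluation at a point of $\prod_j\mathcal X_j$ is a pseudo-expectation, so $\|A\|\le\mathrm{Opt}_\ell(A)$.

We measure the bound against Gaussian averages of bilinear norms. Let $g_j\sim\mathcal N(0,I_{n_j})$ be independent. For $n_j\times n_j$ matrices $B_j$, put
$$G(B_1,\dots,B_k)=\Big(\mathbf E\max_{y\in\mathcal X_{d-1},\,z\in\mathcal X_d}A(B_1g_1,\dots,B_kg_k,y,z)^2\Big)^{1/2}.$$
For $J\subset\{1,\dots,k\}$, put
$$G_J=\max\{G(B_1,\dots,B_k):\ B_j=I\text{ for }j\in J,\ \ \|B_j\|_F\le1\text{ for }j\notin J\}.$$

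**Theorem 3.1.** *For every $d\ge3$ and $\epsilon>0$ there are $\ell$ and $C$, depending only on $d$ and $\epsilon$, such that in the above situation*
$$\|A\|\le\mathrm{Opt}_\ell(A)\le CN^\epsilon\prod_{J\subset\{1,\dots,k\}}G_J^{1/2^k}.\tag{3}$$

For $d=3$ the product is $\sqrt{G_{\{1\}}G_\emptyset}$. The classical $\sqrt n$ guarantees correspond to $G_{\{1\}}$ alone, that is, to a standard Gaussian first argument. The theorem replaces this quantity with its geometric mean with $G_\emptyset$, the norm obtained when the first argument ranges over the unit Euclidean ball.

### 3.2. On the scope of Theorem 3.1

Let $a_j=(\mathbf E\|g_j\|^2_{\mathcal X_j})^{1/2}$ and $b_j=\max_{|u|=1}\|u\|_{\mathcal X_j}$. By independence of the $g_j$,
$$G_J\le\|A\|\prod_{j\in J}a_j\prod_{j\notin J}b_j.$$
Each $j$ belongs to half of the sets $J$. Hence (3) gives
$$\mathrm{Opt}_\ell(A)\le CN^\epsilon\prod_{j\le d-2}\sqrt{a_jb_j}\ \|A\|.\tag{4}$$

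**Corollary 3.2.** *Relation (1) holds for arbitrary ellitopes, provided the last two are semidefinite representable. If $j\le d-2$ and $\mathcal X_j$ is a $\|\cdot\|_p$-ball with $2\le p<\infty$, its factor in (1) can be replaced with $n_j^{1/2-1/(2p)}$.*

*Proof.* Normalize all the ellitopes by Lemma 2.2. Then $b_j\le\sqrt{2\min[n_j,K_j]}$. Lemma 2.1, applied to $g_j/\sqrt{2n_j}$, gives $a_j\le C_d\sqrt{2n_j}\ln^{d/2}(2K_j)$. A $\|\cdot\|_p$-ball of radius $n^{1/p-1/2}$ is already normalized and has $b=n^{1/2-1/p}$. Substitute these estimates into (4) and absorb the logarithms into $N^\epsilon$. ∎

If one of the last two factors is a $\|\cdot\|_p$-ball with irrational $p$, replacing $p$ with a nearby rational costs only another factor $N^\epsilon$.

**Remark 3.3.** Let $f(x)=A(x,\dots,x)$ with $A$ symmetric, and let all $\mathcal X_j=\mathcal X$. By polarization,
$$\max_{\mathcal X}|f|\le\|A\|\le\frac{d^d}{d!}\max_{\mathcal X}|f|.$$
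So Corollary 3.2 applies equally to the maximum modulus of a homogeneous polynomial.

**Remark 3.4.** The exponent $1/4$ cannot be improved at any fixed level. Let all $\mathcal X_j$ be the unit ball of $\mathbf R^n$, and let $A$ have independent standard Gaussian coefficients. With high probability, $\|A\|=O(\sqrt n)$. By [17, 18], for every fixed degree there is, with high probability, a pseudo-expectation on the unit sphere with $\mathsf EA(x,\dots,x)\ge n^{d/4-\epsilon}$. Setting $x_1=\dots=x_d=x$ gives $\mathrm{Opt}_\ell(A)/\|A\|=\Omega(n^{(d-2)/4-\epsilon})$.

## 4. Bounding robust norms of uncertain matrices

### 4.1. Ellitopic uncertainty

Let $\mathcal X\subset\mathbf R^n$ and the polar $\mathcal B_*\subset\mathbf R^m$ of $\mathcal B$ be basic ellitopes of sizes $K$ and $L$. Let $\mathcal E\subset\mathbf R^S$ be a basic ellitope of size $M$, and assume that all three are semidefinite representable. The robust norm of the uncertain matrix $\mathcal A=\{\sum_s\xi_sA_s:\xi\in\mathcal E\}$ is
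$$\|\mathcal A\|_{\mathcal B,\mathcal X}=\max\Big\{\sum_s\xi_s\,y^TA_sz:\ \xi\in\mathcal E,\ y\in\mathcal B_*,\ z\in\mathcal X\Big\}.$$
Any of the three arguments can be placed first, so Corollary 3.2 yields the following.

**Proposition 4.1.** *For every $\epsilon>0$, the robust norm has an efficiently computable upper bound, convex in $(A_1,\dots,A_S)$, which is tight within the factor*
$$C(\epsilon)N^\epsilon\min\big\{S\min[S,M],\ n\min[n,K],\ m\min[m,L]\big\}^{1/4}.$$

For ellipsoidal uncertainty the factor is $S^{1/4}N^\epsilon$, whatever the two norms are. For box uncertainty and a Euclidean norm on the image space it is $m^{1/4}N^\epsilon$, whatever the ranks of the $A_s$ are. For perturbations of rank of order $m$, the factor in [1] is of order at least $\sqrt m$.

As in [1], the result extends to convex hulls of finitely many ellitopes by taking the maximum of the bounds over the pieces. A nominal matrix is handled by adding the bound of [1] on its norm. Indeed, by symmetry of $\mathcal E$, the robust norm of $A_{\rm nom}+\mathcal A$ is at least the norm of each summand.

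### 4.2. Box uncertainty with arbitrary ellitopic norms

When the uncertainty is a box and both norms have large ellitopic size, Theorem 3.1 still gives a gain, provided the individual perturbations are small relative to the robust norm.

**Proposition 4.2.** *Let $\mathcal E=[-1,1]^S$. Suppose we are given numbers $\delta_s\ge\|A_s\|_{\mathcal B,\mathcal X}$ with $\Delta=\sum_s\delta_s>0$. For every $\epsilon>0$ one can efficiently compute $\mathrm{Opt}$ such that*
$$\|\mathcal A\|_{\mathcal B,\mathcal X}\le\mathrm{Opt}\le C(\epsilon)N^\epsilon\,(S\Delta)^{1/4}\,\|\mathcal A\|_{\mathcal B,\mathcal X}^{3/4}.$$

*Proof.* Put $p_s=\delta_s/(2\Delta)+1/(2S)$, so that $\sum_sp_s=1$. In the variables $\sqrt{p_s}\,\xi_s$ the box lies in the unit Euclidean ball. For $y\in\mathcal B_*$ and $z\in\mathcal X$,
$$\sum_s\frac{(y^TA_sz)^2}{p_s}\le2\Delta\sum_s|y^TA_sz|\le2\Delta\|\mathcal A\|_{\mathcal B,\mathcal X}.$$
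Hence $G_\emptyset^2\le2\Delta\|\mathcal A\|_{\mathcal B,\mathcal X}$. Since $p_s\ge1/(2S)$, we also have $G_{\{1\}}\le O(1)\sqrt{S\ln(2S)}\,\|\mathcal A\|_{\mathcal B,\mathcal X}$. Now apply (3). ∎

### 4.3. Application to cubic forms on the Boolean cube

Let $f(x)=\sum_{i<j<l}c_{ijl}x_ix_jx_l$ have $m$ nonzero real coefficients, and let $f^*$ be its maximum over $\{\pm1\}^n$. Up to scaling, $f^*$ is the advantage over a random assignment in weighted Max-3XOR [19].

**Proposition 4.3.** *For every $\epsilon>0$ one can compute in polynomial time an upper bound on $f^*$ which does not exceed*
$$C(\epsilon)\min\Big\{m^{1/5+\epsilon}f^*,\ \ n^{1/4+\epsilon}\Big(\sum|c_{ijl}|\Big)^{1/4}(f^*)^{3/4}\Big\}.$$

In particular, let $\sum|c_{ijl}|=1$. Then for every instance with $f^*\le n^{-1/3-\epsilon}$ one can certify in polynomial time that $f^*=o(1)$. The guarantees of [4, 7] require $f^*$ to be essentially below $n^{-1/2}$.

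*Proof.* Delete unused variables, so that $n\le3m$. Let $A$ be the symmetric trilinear form of $f$, with all three arguments in the unit box, and let $A_s$ be its slices. By Remark 3.3, $f^*\le\|A\|\le\frac92f^*$. Let $\delta_s$ be the sum of the magnitudes of the entries of $A_s$. Proposition 4.2 then gives the second estimate.

For the first estimate, take $D=1,2,4,\dots$ and group together the slices whose number of nonzero entries lies in $(D/2,D]$. There are $O(\ln 2m)$ nonempty groups. Each has $S\le12m/D$ slices and defines a form of norm at most $\|A\|$.

For independent Rademacher vectors $y,z$, two applications of Khintchine's inequality give $\mathbf E|y^TA_sz|\ge\frac12\|A_s\|_F$. Hence, within a group,
$$\Delta=\sum_s\delta_s\le\sqrt D\sum_s\|A_s\|_F\le2\sqrt D\,\|A\|.$$
Bound the norm of the group by the smaller of $\Delta$ and the quantity from Proposition 4.2. This is at most
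$$Cm^\epsilon\min\big[D^{1/2},\,m^{1/4}D^{-1/8}\big]\,\|A\|\le Cm^{1/5+\epsilon}\|A\|.$$
Sum over the groups and adjust $\epsilon$. ∎

The entry $m^{1/4}$ in the table of Section 1 is what the same grouping yields from the $\sqrt S$ guarantee of [4].

## Appendix A. Proofs

### A.1. Proofs of Lemmas 2.1 and 2.2

*Lemma 2.1.* Take $t\in\mathcal T$ with $\mathbf E\,\zeta^TT_i\zeta\le t_i$ for all $i$. If $t_i=0$, then $T_i\zeta=0$ almost surely. Therefore $\|\zeta\|_{\mathcal X}\le\max_{i:\,t_i>0}f_i$, where $f_i=|T_i^{1/2}\zeta|/\sqrt{t_i}$. Gaussian hypercontractivity [20, Chapter 5] and Minkowski's inequality give $\|f_i\|_{L_q}\le(q-1)^{d/2}$ for $q\ge2$. The $L_q$ norm of the maximum is thus at most $K^{1/q}(q-1)^{d/2}$. Take $q=4+\ln K$. ∎

*Lemma 2.2.* Let $\bar X$ maximize $\ln\det X$ over $\mathcal S$, and let $\bar t$ maximize $\sum_i\ln t_i$ over $\mathcal T$. The optimality conditions give $\mathrm{Tr}(\bar X^{-1}X)\le n$ on $\mathcal S$ and $\sum_it_i/\bar t_i\le K$ on $\mathcal T$. Choose coordinates in which
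$$\frac1{2n}\bar X^{-1}+\frac1{2K}\sum_i\frac{T_i}{\bar t_i}=I.$$
Then $\mathrm{Tr}\,X\le1$ on $\mathcal S$ and $I/(2n)\preceq\bar X$. So $\mathcal X$ is normalized, and $\|x\|_{\mathcal X}\le\sqrt{2n}\,|x|$. Also $T_i\preceq2K\bar t_iI$ for all $i$, whence $\|x\|_{\mathcal X}\le\sqrt{2K}\,|x|$. ∎

### A.2. Orders of growth

The rest of the appendix proves Theorem 3.1. We use the following facts, valid whenever the level is large enough for the polynomials involved. In them, $F$ is a sum of squares.

- The functional $\mathsf E[F\,\cdot\,]$ is nonnegative on squares, so it obeys the Cauchy–Schwarz inequality.
- The same is true of the product of two copies of this functional, acting on polynomials in two sets of variables $x,x'$, because its moment matrix is a Kronecker product. We write $\mathsf E\mathsf E'$ for the product of two copies of $\mathsf E$.
- $|\mathsf E[Fx^\alpha]|\le\mathsf EF$ for every monomial $x^\alpha$. Indeed, properties 1 and 2 give $\mathsf E[Fx^{2\alpha}]\le\mathsf EF$ by induction on the degree, and Cauchy–Schwarz applies.
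- If $\mathsf EF=1$, then $\mathsf E[Fyy^T]\in\mathcal S_{d-1}$ and $\mathsf E[Fzz^T]\in\mathcal S_d$, by property 3.

Suppose that Theorem 3.1 fails for some $d$ and $\epsilon$. Then for every integer $\nu\ge d$ there are data with $\|A\|_F=1$ and a pseudo-expectation $\mathsf E$ of level $\nu$ such that
$$\mathsf EA(x_1,\dots,x_d)>\nu N^\epsilon\prod_JG_J^{1/2^k}.\tag{5}$$
The left-hand side is at most $N^{d/2}$. Since the last two ellitopes are normalized,
$$\tfrac12N^{-(k+3)/2}\le G_J\le N^{k/2};$$
for the lower bound, take $B_j=I/\sqrt{n_j}$ for $j\notin J$. Consequently $N=N_\nu\to\infty$.

From now on all objects are sequences indexed by $\nu$, and we suppress the index. Fix a nonprincipal ultrafilter on the integers. Statements about sequences need only hold on a set of $\nu$ belonging to the ultrafilter. In particular, one of any fixed finite list of exhaustive alternatives always holds. For a real sequence $a$, define its *order* as the limit along the ultrafilter
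$$\operatorname{ord}a=\lim\frac{\ln|a_\nu|}{\ln N_\nu}\in[-\infty,\infty].$$
Constant factors and powers of $\ln N$ do not affect orders. The order of a sum of $O(\ln N)$ terms is at most the order of its largest term.

A vector of polynomials is *moderate* if its degree is bounded and its dimension and coefficients are bounded by a fixed power of $N$. For a moderate polynomial $f$, the number $\mathsf Ef$ is defined for large $\nu$ and is bounded by a fixed power of $N$. A *weight* is a moderate sum of squares $F$ with $\mathsf EF=1$.

For a moderate vector $w$, put $\rho_q=\mathsf E(ww^T)^{\otimes q}$ and
$$h(w)=\sup_{q\ge1}\frac1q\operatorname{ord}\|\rho_q\|_F,\qquad \tau(w)=\sup_{F\text{ a weight}}\operatorname{ord}\big\|\mathsf E[Fww^T]\big\|_F .$$
Both lie in $[-\infty,\infty)$. With $w'=w(x')$, we have $\|\rho_q\|_F^2=\mathsf E\mathsf E'\langle w,w'\rangle^{2q}$. Thus $h(w)$ measures how large the inner product of two independent copies of $w$ can be.

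### A.3. A de Finetti type theorem

The next theorem says that a large high moment of $\langle w,w'\rangle$ is always accounted for by the second moment matrix of $w$ under a single weight.

**Theorem A.1.** *For every moderate vector $w$, $h(w)\le\tau(w)$.*

The idea is to choose, among the projectors that nearly attain $h(w)$, one of nearly maximal rank. We show that a tensor power of it is largely captured by a *product* of projectors of about the same total rank. Theorem 2.3 then removes the tensor power.

*Proof.* We may assume that $h(w)$ is finite. Multiplying $w$ by a power of $N$ shifts $h$ and $\tau$ equally, so we may assume $h(w)=0$. Let $w$ take values in $H=\mathbf R^n$, where $n\le N^c$ for a constant $c>0$.

By Cauchy–Schwarz, $\|\mathsf Ew^{\otimes l}\|_F^2=\mathsf E\mathsf E'\langle w,w'\rangle^l\le\|\rho_l\|_F$. Hence, for every fixed $l$ and every $T\in H^{\otimes l}$, the *value* $v(T)=\mathsf E\langle T,w^{\otimes l}\rangle$ satisfies
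$$\operatorname{ord}v(T)\le\operatorname{ord}\|T\|_F.\tag{6}$$

**1°. The critical rate.** For fixed $m$ and a nonzero orthoprojector $P$ on $H^{\otimes m}$, define its *rate* and *defect* by
$$r(P)=\frac1m\operatorname{ord}\operatorname{Rank}P\in[0,c],\qquad e(P)=\frac{r(P)}2-\frac1m\operatorname{ord}\mathrm{Tr}(P\rho_m).$$
By (6), $e(P)\ge0$.

For every $\eta\in(0,1)$ there is a projector of defect at most $\eta$. To see this, choose $q$ with $\operatorname{ord}\|\rho_q\|_F\ge-\eta q$. The eigenvalues of $\rho_q$ below $N^{-(c+1)q}$ sum to at most $N^{-q}$. The others fall into $O(\ln N)$ dyadic groups $[\lambda,2\lambda)$. Some group, with $R$ members, has $\operatorname{ord}(\lambda\sqrt R)\ge-\eta q$, and its spectral projector has defect at most $\eta$.

We can therefore define
$$r_*=\inf_{\eta>0}\ \sup\{r(P):\ e(P)\le\eta\},$$
where the supremum is over all $m$ and $P$.

Fix $\delta\in(0,1/2)$. Choose $\eta\in(0,\delta/4]$ such that $e(P)\le\eta$ implies $r(P)\le r_*+\delta/2$. Then every orthoprojector $Q$ on any $H^{\otimes m}$ satisfies
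$$\hat r\ge\max[r(Q),\,r_*+\delta]\quad\Longrightarrow\quad\operatorname{ord}\mathrm{Tr}(Q\rho_m)\le m(\hat r/2-\eta).\tag{7}$$
This is immediate when $e(Q)>\eta$. Otherwise $r(Q)/2\le\hat r/2-\delta/4$, and (7) follows from $e(Q)\ge0$.

**2°. The initial tensor.** Put $\theta=\delta\eta$. By the definition of $r_*$, there are $q$ and a projector $P$ on $H^{\otimes q}$ with $e(P)\le\theta$ and $r(P)\ge r_*-\delta$. The sum of the $\operatorname{Rank}P$ largest eigenvalues of $\rho_q$ is at least $\mathrm{Tr}(P\rho_q)$. Group these eigenvalues dyadically as in 1°, and take the group with the largest sum.

We obtain a projector $\Pi$ of rank $R\le\operatorname{Rank}P$ and a number $\lambda>0$ such that $\rho_q\succeq\lambda\Pi$ and $\operatorname{ord}(\lambda R)\ge q(r(P)/2-\theta)$. Let $T_0=\Pi/\sqrt R$. We view it as a tensor with $2q$ slots, $q$ for the rows and $q$ for the columns. Then
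$$\|T_0\|_F=1,\qquad\operatorname{ord}v(T_0)\ge-\theta q,\qquad\operatorname{ord}(\lambda R)\ge q(r_*/2-\delta).\tag{8}$$

**3°. The doubling process.** We view $T_0^{\otimes m}$ as a tensor with the same $2q$ slots, each now carrying the space $H^{\otimes m}$. At stage $i=0,1,\dots$ we have $m=2^i$, a set $\Lambda$ of $2q-i$ *live* slots, and a tensor $T\in(H^{\otimes m})^{\otimes\Lambda}$ with three properties:

- **(a)** $T$ is obtained from $T_0^{\otimes m}$ by applying, in each slot, a linear map of norm at most 1. In the slots outside $\Lambda$ this map is scalar-valued.
- **(b)** $\operatorname{ord}v(T)\ge\operatorname{ord}\|T\|_F+m(i\eta/2-\theta q)$.
- **(c)** $\operatorname{ord}v(T)\ge-m(\theta q+ci/2)$.

By (8), these hold at stage 0 with $T=T_0$. By (a), (c) and (6), the orders in (b) are finite. Comparing (b) with (6), we see that every stage that is reached satisfies
$$i\le2\theta q/\eta=2\delta q<q.\tag{9}$$

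For $j\in\Lambda$, let $T_{(j)}$ be $T$ written as a matrix with rows indexed by slot $j$. Put $\sigma_j=T_{(j)}T_{(j)}^T/\|T\|_F^2$, which is positive semidefinite with trace 1. Let $P_j$ be its spectral projector for the eigenvalues that are at least $N^{-m(r_*+\delta)}$. Then
$$\operatorname{Rank}P_j\le N^{m(r_*+\delta)}.$$
Put $\bar T=(\bigotimes_{j\in\Lambda}P_j)T$. If $|v(\bar T)|\ge|v(T)|/2$, the process stops.

**4°. Passing to the next stage.** Suppose that the process does not stop, so that $|v(T-\bar T)|\ge|v(T)|/2$. Expand $I-\bigotimes_jP_j$ as a telescoping sum. We find a slot $j$ and a tensor $T'$ with $\operatorname{ord}v(T')\ge\operatorname{ord}v(T)$. Here $T'$ is obtained from $T$ by applying $I-P_j$ in slot $j$, and either $P_{j'}$ or the identity in each other live slot $j'$.

Split $I-P_j$ into spectral projectors of $\sigma_j$: one for the eigenvalues below $N^{-C'}$, and $O(\ln N)$ dyadic ones. The first contributes to $T'$ a tensor of squared norm at most $N^{cm-C'}\|T\|_F^2$. By (6) and (b), the value of this tensor has smaller order than $v(T)$ when the constant $C'$ is large.

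Hence there is a spectral projector $Q$ of $\sigma_j$, with eigenvalues in $[\mu,2\mu)$ and $N^{-C'}\le\mu\le N^{-m(r_*+\delta)}$, such that applying $Q$ to slot $j$ of $T'$ gives a tensor $U$ with
$$\operatorname{ord}v(U)\ge\operatorname{ord}v(T).$$

Let $M=U_{(j)}$. We have $M=QM$ and $MM^T\preceq\|T\|_F^2\,Q\sigma_jQ$. Therefore
$$\|M^TM\|_F=\|MM^T\|_F\le\sqrt{2\mu}\,\|T\|_F^2.\tag{10}$$
Since $\operatorname{Rank}Q\le1/\mu$, we can apply (7) with $m\hat r=-\operatorname{ord}\mu$. Together with (6), this gives
$$\operatorname{ord}\mathrm{Tr}(Q\rho_m)\le\min\big[-\tfrac12\operatorname{ord}\mu-m\eta,\ \ cm/2\big].\tag{11}$$
Put $X=w^{\otimes m}$ and $Z=X^{\otimes(|\Lambda|-1)}$. By Cauchy–Schwarz,
$$v(U)^2=\big(\mathsf E\langle QX,MZ\rangle\big)^2\le\mathrm{Tr}(Q\rho_m)\ \mathsf E[Z^TM^TMZ].\tag{12}$$

Define $T^+=n^{-m/2}M^TM$, and merge the two copies of each remaining live slot into one slot carrying $H^{\otimes2m}$. This tensor is the contraction of slot $j$ of $U\otimes U$ with the unit vector $n^{-m/2}I\in H^{\otimes m}\otimes H^{\otimes m}$. So it has property (a) at stage $i+1$, with live slots $\Lambda\setminus\{j\}$.

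Its value is $v(T^+)=n^{-m/2}\,\mathsf E[Z^TM^TMZ]$. By (10)–(12),
$$\operatorname{ord}\frac{v(T^+)}{\|T^+\|_F}\ge2\operatorname{ord}\frac{v(T)}{\|T\|_F}+m\eta,\qquad\operatorname{ord}v(T^+)\ge2\operatorname{ord}v(T)-cm.$$
These inequalities give (b) and (c) at stage $i+1$. In view of (9), the process must stop.

**5°. A product of projectors.** At termination, (6), (c) and (9) give
$$\operatorname{ord}\|\bar T\|_F\ge\operatorname{ord}v(\bar T)\ge-mq(\theta+c\delta).\tag{13}$$
The tensor $\bar T$ is obtained from $T_0^{\otimes m}$ by applying, in each slot, a map of norm at most 1 and rank at most $N^{m(r_*+\delta)}$. Let $W_1,\dots,W_q$ be the orthoprojectors onto the row spaces of the maps in the $q$ row slots, and let $W=W_1\otimes\dots\otimes W_q$. With the tensor factors reordered in the obvious way,
$$\|\bar T\|_F^2\le R^{-m}\|W\Pi^{\otimes m}\|_F^2=R^{-m}\,\mathrm{Tr}(W\Pi^{\otimes m})\le(\lambda R)^{-m}\,\mathrm{Tr}(W\rho_q^{\otimes m}).\tag{14}$$

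Consider the $q$-linear form on $n\times n$ matrices
$$\Theta(B_1,\dots,B_q)=\mathsf E\prod_{j\le q}w^TB_jw.$$
We have $\operatorname{ord}\|\Theta\|_F=\operatorname{ord}\|\rho_q\|_F\le0$. By Theorem 2.3,
$$\mathrm{Tr}(W\rho_q^{\otimes m})=\Theta^{\otimes m}(W_1,\dots,W_q)\le\big(\|\Theta\|_{\rm inj}\|\Theta\|_F\big)^{m/2}N^{mq(r_*+\delta)/2}.$$
Combine this with (8), (13) and (14). The terms containing $r_*$ cancel, and we get
$$\operatorname{ord}\|\Theta\|_{\rm inj}\ge-q(4\theta+4c\delta+3\delta)\ge-(4c+4)\delta q.\tag{15}$$

**6°. Extracting a weight.** The form $\Theta$ depends only on the symmetric parts of its arguments. A complex symmetric matrix of Frobenius norm at most 1 is a combination, with coefficients $\pm1,\pm\mathrm i$, of four real positive semidefinite matrices of Frobenius norm at most 1. So there are real $B_j\succeq0$ with $\|B_j\|_F\le1$ and $\Theta(B_1,\dots,B_q)\ge4^{-q}\|\Theta\|_{\rm inj}$.

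The polynomials $f_j=w^TB_jw$ are moderate sums of squares. Put $\alpha_0=1$ and $\alpha_j=\mathsf E[f_1\cdots f_j]$. The monomial bound of Section A.2 gives $0\le\alpha_j\le N^{O(1)}\alpha_{j-1}$. By (15), $\alpha_q$ has finite order, and hence so does every $\alpha_j$. Thus $F_j=f_1\cdots f_{j-1}/\alpha_{j-1}$ is a weight, and
$$\frac{\alpha_j}{\alpha_{j-1}}=\mathrm{Tr}\big(B_j\,\mathsf E[F_jww^T]\big)\le\big\|\mathsf E[F_jww^T]\big\|_F.$$
Multiplying over $j$ gives $\operatorname{ord}\alpha_q\le q\tau(w)$. By (15), $\tau(w)\ge-(4c+4)\delta$. Since $\delta$ is arbitrary, $\tau(w)\ge0=h(w)$. ∎

### A.4. Comparison with Gaussian arguments

**Proposition A.2.** *Let $F$ be a weight. For $j\le k$, let $v_j$ be a moderate vector in $\mathbf R^{n_j}$, and let $B_j$ be an $n_j\times n_j$ matrix of spectral norm at most 1. Then*
$$\operatorname{ord}\mathsf E\big[F\,A(B_1v_1,\dots,B_kv_k,y,z)\big]\le\operatorname{ord}G(B_1,\dots,B_k)+\frac12\sum_{j\le k}h(v_j).$$

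*Proof.* **1°.** Write $\pi=\mathsf E[F\,\cdot\,]$, and put
$$Y=\tfrac12\Big(\pi[yy^T]+\tfrac{1}{2n_{d-1}}I\Big)\in\mathcal S_{d-1},\qquad Z=\tfrac12\Big(\pi[zz^T]+\tfrac1{2n_d}I\Big)\in\mathcal S_d.$$
The vectors $\tilde y=Y^{-1/2}y$ and $\tilde z=Z^{-1/2}z$ are moderate, with $\pi[\tilde y\tilde y^T]\preceq2I$ and $\pi[\tilde z\tilde z^T]\preceq2I$.

For a multi-index $s=(s_1,\dots,s_k)$, let $A_s$ be the matrix of the bilinear form
$$(\xi,\zeta)\mapsto A(B_1e_{s_1},\dots,B_ke_{s_k},Y^{1/2}\xi,Z^{1/2}\zeta),$$
where the $e_i$ are the standard basis vectors. Put $v=v_1\otimes\dots\otimes v_k$ and $M_s=\pi[v_s\tilde y\tilde z^T]$. The quantity to be bounded is $V=\sum_s\langle A_s,M_s\rangle$. We may assume that some $A_s$ is nonzero. Let
$$L=\Big(\sum_sA_sA_s^T\Big)^{1/2},\qquad R=\Big(\sum_sA_s^TA_s\Big)^{1/2}.$$
Negative powers of $L$ and $R$ are taken on their ranges.

**2°.** We claim that $\mathrm{Tr}\,L$ and $\mathrm{Tr}\,R$ have order at most $\operatorname{ord}G(B_1,\dots,B_k)$.

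Let $g=g_1\otimes\dots\otimes g_k$ and $A[g]=\sum_sg_sA_s$. Take $\xi\sim\mathcal N(0,I)$ independent of $g$, and put $\zeta=R^{-1}A[g]^T\xi$. Since $\mathbf Egg^T=I$, we have $\mathbf E\zeta\zeta^T\preceq I$ and
$$\mathrm{Tr}\,R=\mathbf E\,\xi^TA[g]\zeta=\mathbf E\,A(B_1g_1,\dots,B_kg_k,Y^{1/2}\xi,Z^{1/2}\zeta).$$
Lemma 2.1 applies to $Y^{1/2}\xi$ and to $Z^{1/2}\zeta$. Hölder's inequality with exponents $2,4,4$ therefore gives
$$\mathrm{Tr}\,R\le C_d^2\ln^d(2N)\,G(B_1,\dots,B_k).$$
The argument for $L$ is symmetric.

**3°.** By Cauchy–Schwarz,
$$\sum_s\|L^{-1/4}A_sR^{-1/4}\|_F^2=\sum_s\langle L^{-1/2}A_s,\,A_sR^{-1/2}\rangle\le\sqrt{\mathrm{Tr}\,L\ \mathrm{Tr}\,R}.$$
Introduce the following moderate polynomials in $(x,x')$:
$$\omega=\langle v,v'\rangle=\prod_j\langle v_j,v_j'\rangle,\qquad a=\frac{\tilde y^TL^{1/2}\tilde y'}{\sqrt{\mathrm{Tr}\,L}},\qquad b=\frac{\tilde z^TR^{1/2}\tilde z'}{\sqrt{\mathrm{Tr}\,R}}.$$
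They satisfy $\pi\pi'[a^2]\le4$, $\pi\pi'[b^2]\le4$, and
$$\sum_s\|L^{1/4}M_sR^{1/4}\|_F^2=\sqrt{\mathrm{Tr}\,L\ \mathrm{Tr}\,R}\ \ \pi\pi'[\omega ab].$$
Since $V=\sum_s\langle L^{-1/4}A_sR^{-1/4},\,L^{1/4}M_sR^{1/4}\rangle$, two more applications of Cauchy–Schwarz give
$$V^2\le\mathrm{Tr}\,L\ \mathrm{Tr}\,R\ \ \pi\pi'[\omega ab]\le2\,\mathrm{Tr}\,L\ \mathrm{Tr}\,R\ \big(\pi\pi'[\omega^2a^2]\big)^{1/2}.\tag{16}$$

**4°.** Put $\bar h=\sum_jh(v_j)$. Separating the factors of $\omega$ by repeated use of Cauchy–Schwarz, we get $\operatorname{ord}\mathsf E\mathsf E'\omega^{4q}\le4q\bar h$ for every fixed $q$.

Take a real number $\beta>\bar h$, and let $u=N^{-\beta}\omega$. The univariate polynomial $1+u^{2q}-u^2$ is nonnegative, hence a sum of squares. Thus
$$\pi\pi'[u^2a^2]\le4+\mathsf E\mathsf E'[u^{2q}a^2FF']\le4+\big(\mathsf E\mathsf E'u^{4q}\big)^{1/2}\big(\mathsf E\mathsf E'(a^2FF')^2\big)^{1/2}.$$
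The last factor is bounded by a power of $N$ independent of $q$. The preceding factor has order at most $2q(\bar h-\beta)$. Taking $q$ large, we obtain $\operatorname{ord}\pi\pi'[\omega^2a^2]\le2\beta$. Substitute this into (16), use 2°, and let $\beta\downarrow\bar h$. ∎

### A.5. Proof of Theorem 3.1

Put $\gamma_J=\operatorname{ord}G_J$. These numbers are finite by Section A.2. We prove the following statement by induction on $i=0,\dots,k$.

**(H$_i$)** *Let $J\subset\{i+1,\dots,k\}$. For $i<j\le k$, let $v_j$ be moderate, and let $B_j=I$ if $j\in J$ and $\|B_j\|_F\le1$ otherwise. Then, for every weight $F$,*
$$\operatorname{ord}\mathsf E\big[F\,A(x_1,\dots,x_i,B_{i+1}v_{i+1},\dots,B_kv_k,y,z)\big]\le2^{-i}\!\!\sum_{J'\subset\{1,\dots,i\}}\!\!\gamma_{J'\cup J}+\frac12\sum_{j>i}h(v_j).$$

**1°.** Statement (H$_0$) follows from Proposition A.2.

**2°.** Assume (H$_{i-1}$), and fix $J$, $v_j$ and $B_j$ as in (H$_i$). Define the moderate vector $w$ by the identity
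$$\langle u,w\rangle=A(x_1,\dots,x_{i-1},u,B_{i+1}v_{i+1},\dots,B_kv_k,y,z),\qquad u\in\mathbf R^{n_i}.$$
With $J'$ running over the subsets of $\{1,\dots,i-1\}$, put
$$\alpha=2^{1-i}\sum_{J'}\gamma_{J'\cup J}+\frac12\sum_{j>i}h(v_j),\qquad\beta=2^{1-i}\sum_{J'}\gamma_{J'\cup\{i\}\cup J}+\frac12\sum_{j>i}h(v_j).$$
The right-hand side of (H$_i$) is $(\alpha+\beta)/2$.

Apply (H$_{i-1}$) with $v_i=w$, first with the set $J$ and then with $J\cup\{i\}$. For every weight $F$ and every $B$ with $\|B\|_F\le1$, we get
$$\operatorname{ord}\mathsf E[F\,w^TBw]\le\alpha+\tfrac12h(w),\qquad\operatorname{ord}\mathsf E[F|w|^2]\le\beta+\tfrac12h(w).$$
The first inequality says that $\tau(w)\le\alpha+h(w)/2$. By Theorem A.1, $h(w)\le2\alpha$. The second inequality now gives $\operatorname{ord}\mathsf E[F|w|^2]\le\alpha+\beta$. Since $\mathsf E[F|x_i|^2]\le1$, Cauchy–Schwarz yields
$$\operatorname{ord}\mathsf E[F\langle x_i,w\rangle]\le(\alpha+\beta)/2,$$
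which is (H$_i$).

**3°.** Statement (H$_k$) with $F=1$ reads
$$\operatorname{ord}\mathsf EA(x_1,\dots,x_d)\le2^{-k}\sum_J\gamma_J.$$
By (5), the left-hand side is at least $\epsilon+2^{-k}\sum_J\gamma_J$. This contradiction proves the theorem. ∎

## References

1. A. Juditsky, G. Kotsalis, A. Nemirovski, *Tight computationally efficient approximation of matrix norms with applications*, arXiv:2110.04389.
2. A. Ben-Tal, A. Nemirovski, *On tractable approximations of uncertain linear matrix inequalities affected by interval uncertainty*, SIAM J. Optim. 12 (2002).
3. S. He, Z. Li, S. Zhang, *Approximation algorithms for homogeneous polynomial optimization with quadratic constraints*, Math. Program. 125 (2010).
4. S. Khot, A. Naor, *Linear equations modulo 2 and the $L_1$ diameter of convex bodies*, SIAM J. Comput. 38 (2008).
5. K. Hou, A. M.-C. So, *Hardness and approximation results for $L_p$-ball constrained homogeneous polynomial optimization problems*, arXiv:1210.8284.
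6. V. Bhattiprolu, M. Ghosh, V. Guruswami, E. Lee, M. Tulsiani, *Weak decoupling, polynomial folds, and approximate optimization over the sphere*, arXiv:1611.05998.
7. J.-T. Hsieh, P. K. Kothari, L. Pesenti, L. Trevisan, *New SDP roundings and certifiable approximation for cubic optimization*, arXiv:2310.00393.
8. F. G. Jeronimo, P. Wu, H. Xu, *An argmax principle for sum-of-squares relaxations on the sphere*, arXiv:2608.02594.
9. V. Bhattiprolu, V. Guruswami, E. Lee, *Sum-of-squares certificates for maxima of random tensors on the sphere*, arXiv:1605.00903.
10. S. B. Hopkins, S. Tiegel, *Algorithms with polynomially-improved approximation factors for the $2\to q$ norm, and applications*, arXiv:2605.25303.
11. N. Guo, P. Yao, H. Zhou, *Exact multiplicativity under conjugate pairing: QMA(k) parallel repetition, channel norms, and entanglement*, arXiv:2612.47141.
12. B. Barak, P. K. Kothari, D. Steurer, *Quantum entanglement, sum of squares, and the log rank conjecture*, Proc. STOC 2017.
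13. F. Lust-Piquard, G. Pisier, *Non commutative Khintchine and Paley inequalities*, Ark. Mat. 29 (1991).
14. G. Pisier, *The operator Hilbert space OH, complex interpolation and tensor norms*, Mem. Amer. Math. Soc. 122 (1996).
15. J. B. Lasserre, *Global optimization with polynomials and the problem of moments*, SIAM J. Optim. 11 (2001).
16. C. W. Scherer, C. W. J. Hol, *Matrix sum-of-squares relaxations for robust semi-definite programs*, Math. Program. 107 (2006).
17. S. B. Hopkins, P. K. Kothari, A. Potechin, P. Raghavendra, T. Schramm, D. Steurer, *The power of sum-of-squares for detecting hidden structures*, arXiv:1710.05017.
18. A. Potechin, G. Rajendran, *Machinery for proving sum-of-squares lower bounds on certification problems*, arXiv:2011.04253.
19. J. Håstad, S. Venkatesh, *On the advantage over a random assignment*, Random Structures Algorithms 25 (2004).
20. S. Janson, *Gaussian Hilbert Spaces*, Cambridge University Press, 1997.
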